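\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\PO}{\mathrm{PO}(V)}
\newcommand{\II}{\mathit{II}}
\newcommand{\E}{\mathcal E}
\newcommand{\C}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\uu}{\mathfrak u}
\newcommand{\hh}{\mathfrak h}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\p}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title[The moduli space of Enriques surfaces]{Rigidity of the fundamental group of the moduli space of Enriques surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
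We show that every injective homomorphism between finite index subgroups of the orbifold fundamental group of the moduli space of Enriques surfaces is, up to complex conjugation, the restriction of an inner automorphism. It follows that the outer automorphism group has order two, that the group has index two in its abstract commensurator, and that all of its finite index subgroups are co-Hopfian. The method is to make an injection act on a graph of cusps, which takes the place of the complex of curves, and to prove that this graph is connected.
\end{abstract}

\maketitle

\section{Introduction}

This paper classifies the injective homomorphisms between finite index subgroups of the orbifold fundamental group of the moduli space $\M$ of complex Enriques surfaces.

Let $L=I_{2,10}$ be the odd unimodular lattice of signature $(2,10)$, and let $V=L\otimes\R$. The positive definite planes in $V$ form a Hermitian symmetric space $D$ of complex dimension 10, with isometry group $\PO=\mathrm O(V)/\pm1$. Let $\Gamma=\mathrm O(L)/\pm1$, and let $\Gamma^+$ be the index 2 subgroup which acts holomorphically. A \emph{root} is a vector $r\in L$ with $r^2=-1$, and its \emph{hyperplane} $H_r\subset D$ consists of the planes orthogonal to $r$. Write $\HH$ for the union of the hyperplanes. The Torelli theorem of Horikawa and Namikawa, in the form given by Allcock, identifies $\M$ with $\Gamma^+\backslash(D-\HH)$ \cite{ho,na,al1}. We give $\M$ the resulting orbifold structure.

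Let $T$ be the universal cover of $D-\HH$, and let $\E$ be the group of all lifts to $T$ of elements of $\Gamma$. With $K=\pi_1(D-\HH)$, we have an exact sequence
\[ 1\to K\to \E\stackrel{p}{\to}\Gamma\to1 . \]
The orbifold fundamental group of $\M$ is the index 2 subgroup $\E^+=p^{-1}(\Gamma^+)$.

\begin{thm}\label{main}
Let $G$ have finite index in $\E$. Every injective homomorphism $\rho:G\to\E$ is conjugation by a unique element of $\E$.
\end{thm}

The corresponding question for $\Gamma$ is answered by Margulis superrigidity \cite{ma}, but that theorem does not apply to $\E$. The kernel $K$ is infinitely generated, and there is no formal reason for an injection to preserve it. Even an automorphism which induces the identity on $\Gamma$ has no formal reason to be inner: if $D-\HH$ is replaced by the complement of a lattice orbit in the hyperbolic plane, then point pushing gives many which are not.

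The outline of our proof is the one Ivanov introduced for mapping class groups \cite{iv}, which Irmak adapted to injections \cite{ir}. We single out certain elements of $\E$, called twists, and show that $\rho$ respects them, so that it acts on a graph. The primitive isotropic characteristic vectors of $L$ fall into two classes, and each such vector has a horoball in $D$ which misses $\HH$ (see Section~\ref{bg}). Fix one class. The \emph{cusp graph} $\C$ has a vertex for each lift to $T$ of a horoball in this class, and an edge for each pair of lifts which meet. Theorem~\ref{main} is deduced from the following.

\begin{thm}\label{conn}
The cusp graph $\C$ is connected.
\end{thm}

The closest earlier work concerns the rank one case, where $D$ is replaced by a complex ball. The groups arising there were studied by Allcock--Carlson--Toledo \cite{act}, and Belegradek proved that they are co-Hopfian when the deleted divisor is smooth and compact \cite{be}. For the moduli space of smooth cubic surfaces, Baldi--Farb--Javanpeykar--Stover showed that the analog of $K$ is characteristic \cite{bfjs}. For Enriques surfaces, Allcock proved that $T$ is contractible and has a CAT(0) completion \cite{al2}, and Borcherds proved that $\M$ is quasi-affine \cite{bo}. We use both results. To our knowledge, it was not known whether $\Out(\E^+)$ is finite, or whether $K$ is characteristic.

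\p{Applications.} Recall that the \emph{abstract commensurator} of a group consists of the isomorphisms between its finite index subgroups, taken up to further restriction. Since conjugate subgroups have the same index, Theorem~\ref{main} immediately gives the next two statements.

\begin{cor}
Let $G$ have finite index in $\E$. Then $G$ is co-Hopfian, $\Aut(G)$ is the normalizer of $G$ in $\E$, and the abstract commensurator of $G$ is $\E$. In particular, $\Out(G)$ is finite and $K\cap G$ is characteristic in $G$.
\end{cor}

\begin{cor}
We have $\Aut(\E^+)\cong\E$. The group $\Out(\E^+)$ has order 2 and is generated by complex conjugation.
\end{cor}

As $T$ is contractible, we also obtain a rigidity theorem of Mostow type.

\begin{cor}
Let $M_1$ and $M_2$ be connected manifolds which are finite orbifold covers of $\M$. Every $\pi_1$-injective continuous map $M_1\to M_2$ is homotopic to a holomorphic or antiholomorphic finite covering.
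\end{cor}

\section{Background}\label{bg}

\p{Cusps.} A vector $v$ in a unimodular lattice is \emph{characteristic} if $v\cdot x\equiv x^2 \pmod 2$ for all $x$. The characteristic vectors form a coset of twice the lattice, and their norms are congruent to the signature modulo 8.

A \emph{cusp} is a primitive isotropic vector of $L$; we often identify a cusp with its negative. It is \emph{even} if it is characteristic and \emph{odd} otherwise. An even cusp lies in the first summand of a splitting $L=I_{1,1}\oplus\II_{1,9}$, and an odd cusp lies in the first summand of a splitting $L=\II_{1,1}\oplus I_{1,9}$ \cite{al1}. Here $\II$ denotes an even unimodular lattice.

If $v$ and $w$ are even cusps, then $(v-w)/2$ is a vector of $L$ of norm $-v\cdot w/2$. Since the parity of the norm is additive, the condition $v\cdot w\equiv0\pmod4$ is an equivalence relation with at most two classes. Orthogonal even cusps are equivalent. The reflection $s_r(x)=x+2(x\cdot r)r$ in a root changes the class, since $v\cdot r$ is odd. We call the two classes \emph{black} and \emph{white}, and use the black cusps to define $\C$. The index 2 subgroup $\E_0<\E$ which preserves colors acts on $\C$.

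\p{Lorentzian lattices.} Let $N$ be $\II_{1,9}$ or $I_{1,9}$. Fix a component of $\{Y\in N\otimes\R: Y^2>0\}$, the \emph{positive cone}. By a \emph{null vector} we mean a primitive vector of $N$ on the boundary of this cone. When $N=I_{1,9}$, the mirrors $r^\perp$ of the vectors of norm $-1$ (again called roots) cut the cone into \emph{chambers}. The second part of the next lemma is well known; the argument is Conway's \cite[Chapter 27]{cs}.

\begin{lem}\label{lor}
\textup{(a)} Join two null vectors of $\II_{1,9}$ by an edge if their product is 1. This graph is connected, and the neighbors of each vertex span a nonempty connected subgraph.

\textup{(b)} Each characteristic null vector $f\in I_{1,9}$ determines a chamber $Q$, which contains $Y+tf$ for all large $t$, uniformly for $Y$ in a compact subset of the cone. This gives a bijection between such vectors and chambers. The simple roots of $Q$ are the roots with $r\cdot f=1$, and any two of them are joined by a chain of simple roots in which consecutive terms are orthogonal.
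\end{lem}

\begin{proof}
In both cases let $f$ be a null vector of the given kind, so that $f^\perp/f$ is $E_8$ with the sign of the form reversed. A vector $x$ has \emph{height} $h=x\cdot f$. If $h\neq 0$, its \emph{position} $\xi$ is the image of $x/h$ in the Euclidean space $\{y:y\cdot f=1\}/\R f$. We have
\begin{equation}\label{prod}
x\cdot x'=\frac{hh'}2\Bigl(|\xi-\xi'|^2+\frac{x^2}{h^2}+\frac{x'^2}{h'^2}\Bigr).
\end{equation}
The positions of the lattice vectors of height 1 form a copy of $E_8$. This lattice has covering radius 1 and is generated by its vectors of length $\sqrt2$.

In case (a), each of these positions carries exactly one neighbor of $f$. By \eqref{prod}, neighbors at distance $\sqrt2$ are adjacent, which gives the second claim. A null vector of height $h\geq2$ has product at most $h/2$ with some neighbor of $f$, and the first claim follows by induction on the product.

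In case (b), every root has odd height. So no mirror meets the convex set $\{(Y\cdot f)^2<Y^2\}$, and we let $Q$ be the chamber containing it. Each position in our copy of $E_8$ carries exactly one root of height 1. These roots are simple, since every positive root is a sum of simple roots, and two of them are orthogonal when their positions are at distance $\sqrt2$. By \eqref{prod}, a root of height $h>1$ has negative product with one of them, so it is not simple. The simple roots span $N\otimes\R$, so $Q$ determines $f$. Every chamber occurs because the reflection group is transitive on chambers.
\end{proof}

\p{Horoballs.} A point $z\in D$ gives a Euclidean norm $|\cdot|_z$ on $V$, obtained by changing the sign of the form on $z^\perp$. The \emph{horoball} of a cusp $c$ is
\[ B_c=\{z\in D: |c|_z<1\}. \]
We have $|x\cdot y|\leq|x|_z|y|_z$, and $|r|_z=1$ when $z\in H_r$. Since $L$ is integral, this gives:

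\begin{fact}\label{meet}
If two distinct sets of the form $B_c$ or $H_r$ meet, then the corresponding vectors are orthogonal. In particular, the horoball of an even cusp misses $\HH$.
\end{fact}

Choose an isotropic $c^*\in V$ with $c\cdot c^*=1$. The \emph{tube coordinates} at $c$ identify $D$ with the set of vectors $\zeta=X+iY$, where $X,Y\in\langle c,c^*\rangle^\perp$ and $Y$ lies in the positive cone. The plane corresponding to $\zeta$ is spanned by the real and imaginary parts of
\[ \omega(\zeta)=c^*+\zeta-\tfrac12\zeta^2c . \]
For isotropic $c'$ we have $|c'|_\zeta^2=2|\omega(\zeta)\cdot c'|^2/Y^2$. So $B_c$ is the convex set $\{Y^2>2\}$.

Let $J$ be a rational isotropic plane containing $c$, and write $J=\langle c,f\rangle$ with $f$ on the boundary of the positive cone. The \emph{flow toward $J$} is $\zeta\mapsto\zeta+itf$ for $t\geq0$. It leaves $\omega(\zeta)\cdot x$ unchanged for all $x\in J^\perp$, while $Y^2$ increases to infinity. Hence it preserves each $H_r$ with $r\perp J$, as well as the complement of $H_r$. It also preserves the horoball of each cusp in $J$, and eventually carries any compact set into that horoball. Flowing points and paths, we obtain:

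\begin{fact}\label{flow}
The horoballs of finitely many cusps in an isotropic plane have nonempty connected intersection.
\end{fact}

Thus $\C$ is a covering space of the graph whose vertices are the black cusps and whose edges are the orthogonal pairs, and $K$ acts simply transitively on each fiber.

\p{Flats.} A \emph{frame} is a sequence of cusps $(c_1,c_2,c_3,c_4)$ with $c_i\cdot c_{i+1}=0$ (indices modulo 4) and with $c_1\cdot c_3$ and $c_2\cdot c_4$ positive. Its \emph{flat} consists of the planes $\langle c_1+sc_3,\,c_2+tc_4\rangle$ with $s,t>0$. The flat meets each $B_{c_i}$ in a half-plane, and consecutive half-planes overlap. So if the flat misses $\HH$, then any lift of it to $T$ meets one component of the preimage of each $B_{c_i}$, and consecutive components meet.

\begin{lem}[Flats]\label{flat}
Suppose that $c_3$ and $c_4$ are even, and that $c_1\cdot c_3$ and $c_2\cdot c_4$ belong to $\{2,4\}$. The flat misses $\HH$, unless both products are 4 and one of the vectors $\frac14(c_1-c_3)\pm\frac14(c_2-c_4)$ lies in $L$.
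\end{lem}

\begin{proof}
Suppose $H_r$ meets the flat. As $r\cdot c_3$ is odd, $r\cdot c_1$ and $r\cdot c_3$ are nonzero integers of opposite sign. The projection of $r$ to $\langle c_1,c_3\rangle$ therefore has norm
\[ 2(r\cdot c_1)(r\cdot c_3)/(c_1\cdot c_3)\leq -2/(c_1\cdot c_3). \]
The same holds for $\langle c_2,c_4\rangle$, and the complement of the frame is negative definite. Since $r^2=-1$, both products are 4, each $r\cdot c_i$ is $\pm1$, and $r$ lies in the span of the frame.
\end{proof}

\p{Twists.} We identify $\mathfrak{so}(V)$ with $\wedge^2V$ by $(x\wedge y)(w)=(y\cdot w)x-(x\cdot w)y$. An isotropic vector $c$ gives an abelian subalgebra $\uu_c=c\wedge c^\perp\cong c^\perp/c$. Its centralizer in $\PO$ is $U_c=\exp\uu_c$. An isotropic plane $J=\langle c,d\rangle$ gives a Heisenberg algebra $\hh_J=J\wedge J^\perp$ of dimension 17, in which
\begin{equation}\label{bracket}
[c\wedge x,\,d\wedge y]=-(x\cdot y)\,c\wedge d .
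\end{equation}
The group $\exp\hh_J$ consists of the isometries acting trivially on $J$ and on $J^\perp/J$. Its center is $Z_J=\exp(\R\, c\wedge d)=U_c\cap U_d$.

Let $a$ be a vertex of $\C$ lying over $v$. The map $p$ takes the stabilizer $P_a<\E$ isomorphically onto the stabilizer of $\pm v$ in $\Gamma$. The \emph{twists} about $a$ are the elements of
\[ A_a=P_a\cap p^{-1}(U_v)\cong\Z^{10}. \]
Every finite index subgroup of $P_a$ acts on $\uu_v$ through a lattice in $\mathrm O(1,9)$. By the Borel density theorem, this action is absolutely irreducible.

Suppose $b$ is a neighbor of $a$ lying over $w$, and let $J=\langle v,w\rangle$. Since $b$ is the only neighbor of $a$ over $w$, and vice versa, we have
\[ P_a\cap p^{-1}(\exp\hh_J)=P_b\cap p^{-1}(\exp\hh_J). \]
We call this group $\Delta(a,J)$. It maps isomorphically onto a lattice in $\exp\hh_J$. Any finite index subgroups of $A_a\cap\Delta(a,J)$ and $A_b\cap\Delta(a,J)$ together generate a finite index subgroup of it.

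\p{The completion.} Give $T$ the metric lifted from $D$, and let $\overline T$ be its completion. The covering map extends to a 1-Lipschitz map $\pi:\overline T\to D$. The following theorem is due to Allcock \cite{al2,al3}; it applies because intersecting hyperplanes are orthogonal.

\begin{thm}\label{cat}
Let $F$ be any set of the hyperplanes $H_r$. The universal cover of $D-\bigcup F$ is contractible, and its metric completion is CAT(0).
\end{thm}

Since $D-\HH$ is a Stein manifold of dimension 10, it has the homotopy type of a complex of dimension at most 10 \cite{af}. So $K$ has cohomological dimension at most 10.

If exactly $k$ hyperplanes pass through $z$, then normal coordinates at $z$ turn them into coordinate hyperplanes of $\mathbb C^{10}$. Linking numbers show that the local fundamental group $\Z^k$ injects into $K$. Near a point over $z$, the space $\overline T$ thus has the \emph{local model} $\widehat{\mathbb C}^k\times\mathbb C^{10-k}$, where $\widehat{\mathbb C}$ is the completion of the universal cover of $\mathbb C-\{0\}$.

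\begin{lem}[Centralizers]\label{cent}
If $k\in K$ is nontrivial, then the image in $\Gamma$ of its centralizer has a finite orbit on the set of hyperplanes.
\end{lem}

\begin{proof}
For a set $F$ of hyperplanes, let $K_F$ be the quotient $\pi_1(D-\bigcup F)$ of $K$. Choose $y\in T$, let $\sigma$ be the geodesic in $\overline T$ from $y$ to $ky$, and let $F$ be the finite set of hyperplanes meeting $\pi(\sigma)$. By the local model, the natural map from $\overline T$ to the completed universal cover of $D-\bigcup F$ is a local isometry near $\sigma$. The image of $\sigma$ is a local geodesic in a CAT(0) space, so its endpoints differ. Thus $k$ is nontrivial in $K_F$. It is then nontrivial in $K_{\gamma F}$ for each $\gamma$ in the image of its centralizer.

A loop representing $k$ lies in some ball in $D$, and this ball meets a finite set $F'$ of hyperplanes. Each $\gamma F$ must therefore contain an element of $F'$. So the image of the centralizer is covered by finitely many cosets of stabilizers of hyperplanes. By Neumann's lemma \cite{ne}, one of these stabilizers has finite index in it.
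\end{proof}

\section{Injections modulo $K$}\label{modk}

Let $G$ have finite index in $\E$, let $\rho:G\to\E$ be injective, and set $\varphi=p\circ\rho$. In this section we assume that $G<\E_0$ and that $\varphi(G)$ lies in the level 3 congruence subgroup of $\mathrm O(L)$, which embeds in $\Gamma$. Both can be arranged by shrinking $G$. Assuming Theorem~\ref{conn}, we will show that $\varphi$ is conjugate to $p$. As in Prasad's treatment of nonuniform lattices \cite{pr}, we begin with the unipotent subgroups.

\begin{lem}\label{abelian}
A 10-dimensional abelian subalgebra $\mathfrak a\subset\mathfrak{so}(V)$ consisting of nilpotent elements equals $\uu_c$ for some isotropic $c$.
\end{lem}

\begin{proof}
The subalgebra lies in the nilradical $\uu_c+\hh_J$ of a minimal parabolic subalgebra, where $J=\langle c,d\rangle$. Here $\hh_J$ has codimension 1, and its abelian subalgebras have dimension at most 9. So $\mathfrak a\cap\hh_J$ has dimension 9, and $\mathfrak a$ contains an element $\eta=c\wedge\lambda+d\wedge w$ with $\lambda\cdot d\neq0$ and $w\in J^\perp$. For $x,y\in J^\perp$, the bracket of $\eta$ with $c\wedge x+d\wedge y$ is $(\lambda\cdot d)\,c\wedge y$ modulo $c\wedge d$. It follows that $\mathfrak a\cap\hh_J=c\wedge J^\perp$. Now \eqref{bracket} gives $w\in J$, so $\mathfrak a=\uu_c$.
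\end{proof}

For a vertex $a$ of $\C$, define
\[ R_a=\{g\in\PO:\varphi(\tau)=g\,p(\tau)\,g^{-1}\mbox{ for all }\tau\in A_a\cap G\}. \]
Our aim is to find a point common to all the $R_a$.

\begin{lem}[Vertices]\label{vertices}
If $a$ lies over $v$, then $R_a$ is a left coset of $U_v$.
\end{lem}

\begin{proof}
It suffices to show that $R_a$ is nonempty. Write $A=A_a\cap G$ and $P=P_a\cap G$.

Suppose $\varphi$ is not injective on $A$. By irreducibility, it kills a finite index subgroup of $A$. Let $b$ be a neighbor of $a$, and let $J$ be the plane spanned by their cusps. As $A_a\cap A_b$ is infinite, $\varphi$ likewise kills a finite index subgroup of $A_b$, and hence one of $\Delta(a,J)$. Then $\rho$ embeds a group of cohomological dimension 17 in $K$, which is impossible.

The eigenvalues of $\varphi(A)$ give finitely many characters of $A$, and $P$ permutes them. They are therefore trivial on $[P',A]$ for some finite index $P'<P$, and this subgroup has finite index in $A$. So the eigenvalues are roots of unity, and the level 3 condition forces them to be 1. Taking logarithms, we get a linear map $\theta:\uu_v\to\mathfrak{so}(V)$ with $\log\varphi(\tau)=\theta(\log p(\tau))$. It is defined over $\Q$, and so it is injective. By Lemma~\ref{abelian}, its image is some $\uu_{v'}$.

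The group $\varphi(P)$ acts on $\uu_{v'}\cong v'^\perp/v'$ by similarities. These preserve a lattice, so they are isometries. Thus $\theta$ pulls the form on $v'^\perp/v'$ back to a $P$-invariant form on $v^\perp/v$. This is a multiple of the given form, by absolute irreducibility, and the multiple is positive since both have signature $(1,9)$. So $\theta(v\wedge x)=s\,v'\wedge\beta(x)$ for a scalar $s$ and an isometry $\beta$. Any isometry of $V$ which sends $v$ to $sv'$ and induces $\beta$ belongs to $R_a$.
\end{proof}

\begin{lem}[Edges]\label{edges}
Let $a$ and $b$ be adjacent vertices over $v$ and $w$, and let $J=\langle v,w\rangle$. Then $R_a\cap R_b$ is a left coset of $Z_J$, and it depends only on $a$ and $J$.
\end{lem}

\begin{proof}
Represent elements of $R_a$ and $R_b$ by $g_a,g_b\in\mathrm O(V)$, and set $v'=g_av$ and $w'=g_bw$. Some commutator of a twist about $a$ and a twist about $b$, both in $G$, is a nontrivial element of $A_a\cap A_b$, and $\varphi$ does not kill it. So $v'$ and $w'$ are not proportional. The element $\Ad(g_a)(v\wedge w)=\Ad(g_b)(v\wedge w)$ lies in $\uu_{v'}\cap\uu_{w'}$, and so equals $s\,v'\wedge w'$ for some $s\neq0$. Hence $g_a$ and $g_b$ both take $J$ to $J'=\langle v',w'\rangle$, and induce isometries $\alpha,\beta:J^\perp/J\to J'^\perp/J'$.

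Applying $\varphi$ to commutators and using \eqref{bracket}, we find that $\alpha(x)\cdot\beta(y)=s\,x\cdot y$ for all $x$ and $y$. So $\beta=s\alpha$ and $s=\pm1$. Changing the sign of $g_b$ if necessary, we have $s=1$. Then $g_aw\in w'+\R v'$ and $g_bv\in v'+\R w'$. After multiplying $g_a$ and $g_b$ on the right by elements of $U_v$ and $U_w$, we may assume that they agree on $J$. Now $g_a^{-1}g_b$ lies in $\exp\hh_J\subset U_vU_w$. Thus $R_a\cap R_b$ is nonempty, and it is a coset of $U_v\cap U_w=Z_J$.

Let $g\in R_a\cap R_b$, and let $b_1$ be another neighbor of $a$, lying over $w_1\in J$. We must show that $g\in R_{b_1}$. The maps $\varphi$ and $gp(\cdot)g^{-1}$ agree on a finite index subgroup of $\Delta(a,J)$. So for $g_1\in R_{b_1}$, the element $g^{-1}g_1$ centralizes $w_1\wedge J^\perp$. It therefore acts on $\uu_{w_1}$ by a similarity which fixes a degenerate hyperplane pointwise. Such a similarity is the identity, so $g\in R_{b_1}$.
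\end{proof}

We write $R(a,J)$ for this coset. A \emph{square} in $\C$ is a cycle $a_1,a_2,a_3,a_4$ lying over a frame $(v_1,v_2,v_3,v_4)$.

\begin{lem}[Squares]\label{squares}
For a square, the four sets $R_{a_i}$ have exactly one common point.
\end{lem}

\begin{proof}
Write $Z_{ij}$ for $Z_{\langle v_i,v_j\rangle}$, and let $J=\langle v_1,v_2\rangle$ and $J'=\langle v_3,v_4\rangle$. There is at most one common point, since $Z_{12}\cap Z_{14}=1$. Choose $g_i\in R_{a_i}\cap R_{a_{i+1}}$ and set $u_i=g_{i-1}^{-1}g_i\in U_{v_i}$, so that $u_1u_2=u_4^{-1}u_3^{-1}$. We can write
\[ u_1=h_1x,\qquad u_2=h_2y,\qquad u_4^{-1}=h_4x',\qquad u_3^{-1}=h_3y', \]
where $x,x'\in Z_{14}$ and $y,y'\in Z_{23}$, and where $h_i\in U_{v_i}$ lies in $\exp\hh_J$ for $i=1,2$ and in $\exp\hh_{J'}$ for $i=3,4$. The relation becomes
\[ h_1(xh_2x^{-1})\,xy=h_4(x'h_3x'^{-1})\,x'y' . \]
The groups $Z_{14}$ and $Z_{23}$ preserve both $J$ and $J'$. No nontrivial element of $\exp\hh_J$ preserves $J'$, and vice versa. Hence
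\[ h_1(xh_2x^{-1})=1,\qquad h_4(x'h_3x'^{-1})=1,\qquad xy=x'y'. \]
The first equation gives $h_1\in U_{v_1}\cap U_{xv_2}=Z_{12}$. Similarly the second gives $h_4\in Z_{34}$, and the third gives $x=x'$. So
\[ g_4x=g_1h_1^{-1}=g_3h_4^{-1}, \]
and this element lies in all four sets.
\end{proof}

Not every frame of black cusps lifts to a square, since its flat may be pierced by hyperplanes. The next lemma supplies enough frames that do.

\begin{lem}[Squares II]\label{exist}
Let $a$ be a vertex over $v$, and write $L=I_{1,1}\oplus\II_{1,9}$ with $v\in I_{1,1}$. Let $f,f'\in\II_{1,9}$ be null vectors with $f\cdot f'=1$, and let $j$ be odd. Then $a$ belongs to a square over a frame $(v,v_2,v_3,v_4)$ with $v_2=jv+2f$ and $v_4=v+2f'$.
\end{lem}

\begin{proof}
Let $v^*\in I_{1,1}$ be isotropic with $v\cdot v^*=2$. The complement of $\langle f,f'\rangle$ in $\II_{1,9}$ is a negative definite copy of $E_8$; choose $n$ in it with $n^2=-4$. Set
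\[ v_3=(2-j)v+2v^*-2f-2jf'+2n . \]
One checks that $(v,v_2,v_3,v_4)$ is a frame with $v\cdot v_3=v_2\cdot v_4=4$. All four vectors are congruent to $v$ modulo $2L$, so they are even, and hence black. The two exceptional vectors of Lemma~\ref{flat} have $E_8$ component $-n/2$, so they do not lie in $L$. The flat therefore misses $\HH$, and its lift through $a$ gives the square.
\end{proof}

\begin{prop}\label{alg}
There is a $g\in\PO$ with $\varphi(x)=g\,p(x)\,g^{-1}$ for all $x\in G$.
\end{prop}

\begin{proof}
Fix a vertex $a$, and use the notation of Lemma~\ref{exist}. The coset $R_a$ is an affine space over $\II_{1,9}\otimes\R$. Each null vector $f$ gives a line $\ell_f=R(a,\langle v,f\rangle)$ in it, with direction $f$. By Lemmas~\ref{squares} and~\ref{exist}, $\ell_f$ meets $\ell_{f'}$ whenever $f\cdot f'=1$. Three null vectors with all products 1 are linearly independent, so their three lines, which meet in pairs, are concurrent. By the second part of Lemma~\ref{lor}(a), the lines of all neighbors of $f$ meet $\ell_f$ in the same point. By the first part, this point is independent of $f$. Call it $q(a)$. It is the only point which lies in $R_a$ and in $R_b$ for every neighbor $b$ of $a$.

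If $a$ belongs to a square, then $q(a)$ is the common point given by Lemma~\ref{squares}, since the two edges of the square at $a$ already determine that point. So $q$ is constant on each square.

Now let $b$ be any neighbor of $a$, lying over $w\in J=\langle v,f\rangle$. The even cusps in $J$ are the primitive vectors $jv+2kf$ of the lattice $\Z v+2(J\cap L)$ for which $j$ is odd. This lattice does not change if $v$ is replaced by another even cusp in $J$. In its Farey graph, the vertices with $j$ even are pairwise nonadjacent and have connected links, so they can be avoided. Thus $v$ is joined to $w$ by a Farey path of even cusps. By Fact~\ref{flow}, this lifts to a path from $a$ to $b$, and by Lemma~\ref{exist} each edge of the lifted path lies in a square. Hence $q(a)=q(b)$.

By Theorem~\ref{conn}, $q$ has a constant value $g$. For $x\in G$ we have $R_{xa}=\varphi(x)R_a\,p(x)^{-1}$, and so $g=\varphi(x)\,g\,p(x)^{-1}$.
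\end{proof}

\begin{prop}\label{integral}
The element $g$ lies in $\Gamma$.
\end{prop}

\begin{proof}
Let $r$ be a root, and let $\mu\in K$ be a meridian of $H_r$. The part of $H_r$ outside the other hyperplanes is connected, so the positively oriented meridians of $H_r$ form one conjugacy class in $K$. The centralizer of $\mu$ in $\E$ therefore maps onto a finite index subgroup of the stabilizer $\Gamma_r$ of $H_r$.

Choose $m>0$ with $\mu^m\in G$. By Proposition~\ref{alg}, $\rho(\mu^m)$ is a nontrivial element of $K$, and the image of its centralizer contains $g\Lambda g^{-1}$ for some finite index $\Lambda<\Gamma_r$. By Borel density, the only line in $V$ with a finite orbit under this group is $\R\,gr$. Lemma~\ref{cent} then shows that $gr$ is proportional to a root, and having norm $-1$, it is a root. The roots generate $L$, so $gL\subset L$. Equality holds since $L$ is unimodular.
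\end{proof}

\section{Subgroups of $\E$}

We keep the assumptions of Section~\ref{modk}. By Propositions~\ref{alg} and~\ref{integral}, we may compose $\rho$ with an inner automorphism of $\E$ so that $p\circ\rho=p$ on $G$. It remains to recognize the images of twists among all lifts of their projections.

\begin{prop}\label{star}
There is a graph map $\rho_\star:\C\to\C$ such that $a$ and $\rho_\star(a)$ lie over the same cusp, and $\rho_\star(xa)=\rho(x)\rho_\star(a)$ for all $x\in G$.
\end{prop}

\begin{proof}
For $x\in\E$, let $\ell(x)=\lim d(y,x^ny)/n$ be its stable translation length on $\overline T$. By the CAT(0) inequality, $x$ moves the midpoint of $[y,xy]$ by at most $\frac12d(y,x^2y)$. Iterating, we see that $\ell(x)=\inf_y d(y,xy)$.

Let $a$ be a vertex over $v$. The function $\ell\circ\rho$ on $A_a\cap G$ extends to a seminorm on $\uu_v$ which is invariant under $P_a\cap G$. This group acts irreducibly and with unbounded image, so the seminorm is zero. Thus for $\tau\in A_a\cap G$ and $\epsilon>0$, the set
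\[ C_\epsilon(\tau)=\{y\in\overline T: d(y,\rho(\tau)y)\leq\epsilon\} \]
is nonempty, closed, and convex.

Call $\tau$ \emph{regular} if $t=p(\tau)$ equals $\exp(v\wedge\lambda)$ with $\lambda^2\neq0$. In this case $(t-1)^2$ is the map $x\mapsto-\lambda^2(v\cdot x)v$. Let $\|\cdot\|_z$ be the Hilbert--Schmidt norm associated to $|\cdot|_z$. Since $t-1$ has trace zero,
\[ |\lambda^2|\,|v|_z^2=\|(t-1)^2\|_z\leq\|t-1\|_z^2=\|t\|_z^2-12 . \]
The right side tends to 0 with $d(z,tz)$. As $\pi$ is 1-Lipschitz, it follows that $\pi(C_\epsilon(\tau))\subset B_v$ for small $\epsilon$. Being connected, $C_\epsilon(\tau)$ then lies in a single lift of $B_v$, which we call $\rho_\star(a)$.

If two twists $\tau,\tau'\in G$ commute, then $\rho(\tau')$ preserves $C_\epsilon(\tau)$. Nearest point projection to $C_\epsilon(\tau)$ does not increase the displacement of $\rho(\tau')$, so $C_\epsilon(\tau)$ meets $C_\epsilon(\tau')$. This shows that $\rho_\star(a)$ does not depend on the regular twist chosen, and equivariance follows.

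Finally, let $b$ be a neighbor of $a$ lying over $w$, and let $J=\langle v,w\rangle$. Choose orthogonal rational vectors $x,y\in J^\perp$ of nonzero norm. After scaling them, $\exp(v\wedge x)$ and $\exp(w\wedge y)$ lift to regular twists about $a$ and $b$ which lie in $G\cap\Delta(a,J)$. These commute by \eqref{bracket}. Hence $\rho_\star(a)$ meets $\rho_\star(b)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first note that a finite index subgroup of $\E$ has trivial centralizer. Indeed, the centralizer lies in $K$ by Borel density, and is then trivial by Lemma~\ref{cent}. This gives uniqueness. It also lets us replace $G$ by a finite index normal subgroup $G_1$: if $\rho$ is the identity on $G_1$, then $x^{-1}\rho(x)$ centralizes $G_1$ for every $x\in G$.

We may therefore assume that we are in the situation of Proposition~\ref{star}. Choose $k\in K$ which agrees with $\rho_\star$ at one vertex. Both maps cover the identity of the graph of black cusps, and $\C$ is a connected covering of that graph by Theorem~\ref{conn}. So $\rho_\star=k$ on all of $\C$. For $x\in G$, the element $x^{-1}k^{-1}\rho(x)k$ lies in $K$ and fixes every vertex. As $K$ acts freely, $\rho(x)=kxk^{-1}$.
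\end{proof}

\section{Connectivity of the cusp graph}

We now prove Theorem~\ref{conn}; nothing here depends on the previous two sections. The strategy is to attach a component of $\C$ to each horoball at an odd cusp (Lemma~\ref{odd}), and then, by induction on dimension, to each stratum of $\overline T-T$ (Proposition~\ref{strata}). A Lefschetz argument shows that only one component occurs.

A \emph{horoball of $\overline T$} is a component of some $\pi^{-1}(B_c)$. It is \emph{odd} if $c$ is odd. By the local model, it maps onto $B_c$, and its intersection with $T$ is a connected cover of $B_c-\HH$.

\begin{lem}[Odd cusps]\label{odd}
Let $b$ be an odd horoball. The vertices of $\C$ which meet $b$ form a nonempty subset of a single component $\kappa(b)$ of $\C$.
\end{lem}

\begin{proof}
Say that $b$ lies over $B_u$. Write $L=\langle u,u^*\rangle\oplus N$ with $N=I_{1,9}$, where $u^*$ is isotropic and $u\cdot u^*=1$, and use the corresponding tube coordinates. By Fact~\ref{meet}, the part of $\HH$ in $B_u$ is the union of the sets
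\[ \{Y\cdot r=0,\ X\cdot r\in\Z\}, \]
where $r$ runs over the roots of $N$.

For each chamber $Q$, the convex set $\Omega_Q=\{Y\in Q,\ Y^2>2\}$ misses $\HH$. We call its lifts in $b$ \emph{rooms}. The null vector $f$ of $Q$ given by Lemma~\ref{lor}(b) is an even cusp of $L$, and we give the rooms over $\Omega_Q$ the color of $f$. The flow toward $J=\langle u,f\rangle$ preserves $\Omega_Q$ and eventually carries any compact set into it. So Fact~\ref{flow} still holds with $\Omega_Q$ included among the horoballs. A black room therefore meets exactly one vertex over each even cusp in $J$, and these vertices are pairwise adjacent. In this way it determines a component of $\C$.

Every even cusp orthogonal to $u$ lies in one of these planes $J$. So, by Facts~\ref{meet} and~\ref{flow}, every vertex meeting $b$ arises from a black room. We must show that all black rooms determine the same component.

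For a simple root $r$ of $Q$ and an integer $j$, the \emph{door} $(r,j)$ of $\Omega_Q$ is the convex subset of $B_u$ where $Y$ lies in the open wall of $r$ and $j<X\cdot r<j+1$. Each door leads from a room to a definite room of the other color. Any two rooms are joined by a path in $b\cap T$, and a generic such path passes from room to room through doors. It thus suffices to fix a white room, over $\Omega_Q$ say, and to compare the rooms behind two of its doors $(r_1,j_1)$ and $(r_2,j_2)$. By Lemma~\ref{lor}(b), we may assume that $r_1\cdot r_2=0$.

The null vector of the chamber $s_{r_i}Q$ is $f_i=f+2r_i$, and $f_1\cdot f_2=4$. Choose a characteristic vector $\chi\in N$ with $\chi\cdot r_i=2j_i+1$. The complement of $\langle r_1,r_2\rangle$ in $N$ is unimodular of signature $(1,7)$, so it has a vector of odd norm. Adding twice this vector to $\chi$ if necessary, we arrange that the even integer $\chi\cdot f_1$ is divisible by 4. Then $\chi\cdot f_2$ is also divisible by 4, and $\chi^2$ is divisible by 8. Hence
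\[ v_2=f_1-\tfrac12(\chi\cdot f_1)u,\qquad v_3=2u^*+\chi-\tfrac14\chi^2u,\qquad v_4=f_2-\tfrac12(\chi\cdot f_2)u \]
are black cusps, and $(u,v_2,v_3,v_4)$ is a frame with $u\cdot v_3=2$ and $v_2\cdot v_4=4$. Its flat misses $\HH$ by Lemma~\ref{flat}. In tube coordinates this flat is
\[ \{X=\chi/2,\ Y=sf_1+tf_2 : s,t>0\}. \]
Here $Y$ lies in $s_{r_1}Q$ when $s>t$ and in $s_{r_2}Q$ when $s<t$. When $s=t$, it lies in the closure of $Q$, on the walls of $r_1$ and $r_2$ and no others. So a path in $B_u$ which crosses the line $s=t$ of the flat can be perturbed, keeping $X=\chi/2$, to enter $\Omega_Q$ by one of our doors and leave by the other. It follows that some lift of the flat meets both of the rooms in question. This lift gives a path in $\C$ over $v_2,v_3,v_4$, whose ends meet the two rooms.
\end{proof}

\begin{lem}[Odd cusps II]\label{odd2}
Let $b_1$ and $b_2$ be horoballs of $\overline T$ which meet, and suppose that their cusps $u_1$ and $u_2$ are orthogonal to a common root. Then $\kappa(b_1)=\kappa(b_2)$.
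\end{lem}

\begin{proof}
We may assume that $J=\langle u_1,u_2\rangle$ is a plane. It is isotropic and orthogonal to a root, so all of its cusps are odd. Join $u_1$ to $u_2$ by a path in the Farey graph of $J\cap L$. The flow toward $J$ preserves $(B_{u_1}\cap B_{u_2})-\HH$. Lifting it, we find a point of $b_1\cap b_2$ lying over the horoballs of all the cusps on this path. So we may assume that $u_1,u_2$ is a basis of $J\cap L$.

The lattice $J^\perp/J$ is unimodular and definite of rank 8, and it contains a root, so it is $I_{0,8}$. Choose $u_i^*\in L$ with $u_i^*\cdot u_j=\delta_{ij}$. Adding the root if necessary, we make their norms even. Adding vectors of $J$, we then make them isotropic and orthogonal. Thus
\[ L=\langle u_1,u_1^*\rangle\oplus\langle u_2,u_2^*\rangle\oplus I_{0,8}. \]
Consider the even cusps
\begin{align*}
v_3&=2u_1+2u_1^*+(1,1,1,1,1,1,1,1),\\
v_4&=2u_2+2u_2^*+(1,1,1,1,-1,-1,-1,-1).
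\end{align*}
They are orthogonal, and after a reflection in a root of $I_{0,8}$ we may assume that they are black. By Lemma~\ref{flat}, the flat of $(u_1,u_2,v_3,v_4)$ misses $\HH$. It meets the connected set $(B_{u_1}\cap B_{u_2})-\HH$, so it has a lift meeting $b_1\cap b_2$. This lift gives two adjacent vertices of $\C$, one meeting $b_1$ and the other meeting $b_2$.
\end{proof}

\p{Strata.} The complement in $L$ of $10-m$ pairwise orthogonal roots is a unimodular lattice $L_S$ of signature $(2,m)$. Their hyperplanes intersect in the symmetric space $D_S$ of $L_S$. The other hyperplanes meeting $D_S$ are those of the roots of $L_S$, and deleting them leaves a connected complex manifold $S$ of dimension $m$. A \emph{stratum} of $\overline T$ is a component of some $\pi^{-1}(S)$. By the local model, it is a covering space of $S$, and a homotopy in $D$ which keeps each point in its own set $S$ lifts uniquely to $\overline T$, given a lift of its starting position.

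Fix a neat finite index subgroup $\Gamma_1<\Gamma^+$ which preserves colors. Let $\Gamma_S$ be the stabilizer of $S$ in $\Gamma_1$, and let $M_S=\Gamma_S\backslash S$. We will use the theorem of Borcherds that there is an automorphic form $\Phi$ of weight 4 on $D$ whose zero set is exactly $\HH$ \cite{bo}.

\begin{lem}\label{stein}
If $2\leq m\leq9$, then $M_S$ is a Stein manifold.
\end{lem}

\begin{proof}
If $m=2$, then $L_S\otimes\Q$ is a sum of two hyperbolic planes, so $\Gamma_S\backslash D_S$ is commensurable with a product of two noncompact modular curves. It is therefore Stein, and so is the complement of a hypersurface in it.

Suppose $m\geq3$. Divide $\Phi$ by the linear forms defining $D_S$, each to its order of vanishing, and restrict to $D_S$. The result is an automorphic form of positive weight with zero set $D_S-S$. A power of it is a section of an ample line bundle on the Baily--Borel compactification of $\Gamma_S\backslash D_S$ \cite{bb}. For each isotropic plane $J$ of $L_S$, the lattice $J^\perp/J$ is definite and unimodular of rank between 1 and 7, so it contains a root. Each isotropic line lies in such a plane. Thus every boundary component lies in the closure of a hyperplane, and the section vanishes there. So $M_S$ is the complement of an ample divisor, and it is affine.
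\end{proof}

We need Stein manifolds for the following property.

\begin{fact}\label{end}
Let $M$ be a connected Stein manifold of dimension at least 2, and let $\widetilde M$ be a connected cover. Every compact subset of $M$ lies in a compact set whose complement has connected preimage in $\widetilde M$.
\end{fact}

Indeed, if $\psi$ is a strictly plurisubharmonic Morse exhaustion, then $M$ is obtained from a regular superlevel set of $\psi$ by attaching cells of dimension at least 2 \cite{af}.

\begin{prop}\label{strata}
One can assign to each stratum $\Sigma$ of dimension at most 9 a component $\kappa(\Sigma)$ of $\C$ so that
\begin{enumerate}
\item $\kappa(\Sigma)=\kappa(b)$ for each horoball $b$ meeting $\Sigma$, and
\item $\kappa(\Sigma)=\kappa(\Sigma')$ for each stratum $\Sigma'$ meeting the closure of $\Sigma$.
\end{enumerate}
The assignment is equivariant under $\E_0$.
\end{prop}

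\begin{proof}
Let $\Sigma$ lie over $S$. The cusp of a horoball meeting the closure of $\Sigma$ belongs to $L_S$. It is therefore odd, and Lemma~\ref{odd2} applies to any two such horoballs which meet. We induct on $m=\dim S$. Equivariance will be clear from the construction.

\emph{The case $m=0$.} Here $\Sigma$ is a point $y$, which lies in no horoball. We have $L=I_{2,0}\oplus I_{0,10}$, and $\pi(y)$ is the span of the first summand. Let $e,e'$ be an orthonormal basis of $I_{2,0}$, and let $r,r'$ be orthogonal roots of $I_{0,10}$. The planes
\[ \langle e+tr,\ e'+t'r'\rangle,\qquad 0\leq t,t'<1, \]
form a flat quadrant with corner $\pi(y)$. We call its two sides \emph{rays}; they run into the horoballs of $e+r$ and $e'+r'$. If the hyperplane of a root meets the quadrant, then the projections of that root to $\langle e,r\rangle$, to $\langle e',r'\rangle$, and to the complement of these are each zero or of negative integral norm. So just one projection is nonzero, and the root lies in $I_{0,10}$. Thus the quadrant meets only hyperplanes through $\pi(y)$, and scaling it toward its corner keeps each point in its own set $S$.

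In normal coordinates the two rays lie on different coordinate axes. By the local model, any lifts of them starting at $y$ bound a lift of the quadrant near $y$, and hence a lift of the whole quadrant. The horoballs into which the two lifted rays run therefore meet, and have the same $\kappa$ by Lemma~\ref{odd2}. As $e,e',r,r'$ vary, any two lifted rays at $y$ are joined by a chain of such pairs. We define $\kappa(y)$ to be the common value.

\emph{The case $m=1$.} Now $L_S=I_{2,1}$, and $\mathrm O(L_S)$ acts on the hyperbolic plane $D_S$ as the reflection group of a triangle with angles $\pi/2$, $\pi/4$, and 0 \cite{vi}. The points of $D_S-S$ are the vertices of angle $\pi/4$, and the side joining such a vertex to the ideal vertex is a ray. The stratum $\Sigma$ is tiled by lifted triangles. Each has one point $y\notin\Sigma$ in its closure, and runs into one horoball $b$ at its ideal vertex; by definition $\kappa(y)=\kappa(b)$. Adjacent triangles share either $y$ or $b$, so all triangles give the same value, which we call $\kappa(\Sigma)$. Every horoball meeting $\Sigma$, and every point of $\overline\Sigma-\Sigma$, occurs for some triangle. This proves (1) and (2).

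\emph{The case $2\leq m\leq9$.} Let $A$ consist of $\overline\Sigma-\Sigma$, together with all $y\in\overline\Sigma$ such that $|c|_{\pi(y)}\leq\frac12$ for some cusp $c$. Each point of $A$ lies in a smaller stratum or in a horoball, and we give it the corresponding value of $\kappa$. This is well defined, by induction and Lemma~\ref{odd2}. It is also locally constant. This is clear at a point of a horoball. At any other point $y\in A$, all nearby points of $A$ lie in smaller strata whose closures contain $y$, and we apply (2).

For a component $\nu$ of $\C$, let $A_\nu$ be the part of $A$ with value $\nu$, and set
\[ W_\nu=\{y\in\overline\Sigma: d(y,A_\nu)<d(y,A-A_\nu)\}. \]
These are disjoint open subsets of $\overline\Sigma$ with $A_\nu\subset W_\nu$. Their union is invariant under the stabilizer of $\Sigma$ in $p^{-1}(\Gamma_1)$, so it meets $\Sigma$ in the preimage of an open set $W\subset M_S$.

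We claim that $M_S-W$ is compact. Consider a sequence leaving every compact subset of $M_S$. A nonisotropic vector of $L_S$ has $|\cdot|_z\geq1$. So by Mahler's criterion, a subsequence either lifts into $A$, or converges in $\Gamma_S\backslash D_S$ to a point outside $M_S$. In the second case, the local model lets us lift it to a sequence converging to a point of $\overline\Sigma-\Sigma$. Either way the sequence enters $W$, which proves the claim.

By Lemma~\ref{stein} and Fact~\ref{end}, the preimage in $\Sigma$ of the complement of some compact subset of $M_S$ lies in a single $W_\nu$. This preimage accumulates at every point of $\overline\Sigma-\Sigma$. It also meets $A\cap b$ for each horoball $b$ meeting $\Sigma$: if $c$ is the cusp of $b$, then $\Sigma\cap b$ covers the connected set $S\cap B_c$, on which $|c|_z$ takes arbitrarily small values. So (1) and (2) hold with $\kappa(\Sigma)=\nu$.
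\end{proof}

\begin{proof}[Proof of Theorem~\ref{conn}]
By Proposition~\ref{strata}, $\kappa$ is a locally constant function on $A=\overline T-T$. Define disjoint open sets $W_\nu\subset\overline T$ as above.

The boundary of the Baily--Borel compactification of $\Gamma_1\backslash D$ has dimension 1. A general linear section of codimension 8 is therefore a smooth projective surface contained in $\Gamma_1\backslash D$, and it meets the image of every 9-dimensional stratum. Let $M$ be the part of this surface where $\Phi$ does not vanish. Then $M$ is affine. By the Lefschetz theorem for quasi-projective varieties \cite[Part II, Theorem 1.2]{gm}, it is connected and its fundamental group surjects onto that of $\Gamma_1\backslash(D-\HH)$. So its preimage in $T$ is connected.

A sequence leaving every compact subset of $M$ accumulates on the image of $\HH$. Arguing as before with Fact~\ref{end}, we see that the preimage of the complement of some compact subset of $M$ lies in a single $W_\nu$. This preimage accumulates on each 9-dimensional stratum $\Sigma$, so $\kappa(\Sigma)=\nu$ for all of them. Every odd horoball meets such a stratum, and thus has $\kappa=\nu$. Finally, each even cusp is orthogonal to an odd cusp, so each vertex of $\C$ meets an odd horoball. Every vertex therefore lies in $\nu$.
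\end{proof}

\begin{thebibliography}{99}

\bibitem{al1} D. Allcock, \emph{The period lattice for Enriques surfaces}, Math. Ann. 317 (2000), 483--488.

\bibitem{al2} D. Allcock, \emph{Asphericity of moduli spaces via curvature}, J. Differential Geom. 55 (2000), 441--451.

\bibitem{al3} D. Allcock, \emph{Completions, branched covers, Artin groups, and singularity theory}, Duke Math. J. 162 (2013), 2645--2689.

\bibitem{act} D. Allcock, J. Carlson, and D. Toledo, \emph{Orthogonal complex hyperbolic arrangements}, Contemp. Math. 312 (2002), 1--8.

\bibitem{af} A. Andreotti and T. Frankel, \emph{The Lefschetz theorem on hyperplane sections}, Ann. of Math. 69 (1959), 713--717.

\bibitem{bb} W. Baily and A. Borel, \emph{Compactification of arithmetic quotients of bounded symmetric domains}, Ann. of Math. 84 (1966), 442--528.

\bibitem{bfjs} G. Baldi, B. Farb, A. Javanpeykar, and M. Stover, \emph{Automorphisms of the moduli space of smooth cubic surfaces and its fundamental group}, arXiv:2605.16658.

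\bibitem{be} I. Belegradek, \emph{Complex hyperbolic hyperplane complements}, Math. Ann. 353 (2012), 545--579.

\bibitem{bo} R. Borcherds, \emph{The moduli space of Enriques surfaces and the fake monster Lie superalgebra}, Topology 35 (1996), 699--710.

\bibitem{cs} J. Conway and N. Sloane, \emph{Sphere packings, lattices and groups}, 3rd ed., Springer, 1999.

\bibitem{gm} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem{ho} E. Horikawa, \emph{On the periods of Enriques surfaces. I}, Math. Ann. 234 (1978), 73--88.

\bibitem{ir} E. Irmak, \emph{Superinjective simplicial maps of complexes of curves and injective homomorphisms of subgroups of mapping class groups}, Topology 43 (2004), 513--541.

\bibitem{iv} N. Ivanov, \emph{Automorphisms of complexes of curves and of Teichm\"uller spaces}, Internat. Math. Res. Notices (1997), 651--666.

\bibitem{ma} G. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

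\bibitem{na} Y. Namikawa, \emph{Periods of Enriques surfaces}, Math. Ann. 270 (1985), 201--222.

\bibitem{ne} B. H. Neumann, \emph{Groups covered by permutable subsets}, J. London Math. Soc. 29 (1954), 236--248.

\bibitem{pr} G. Prasad, \emph{Strong rigidity of $\Q$-rank 1 lattices}, Invent. Math. 21 (1973), 255--286.

\bibitem{vi} E. Vinberg, \emph{On groups of unit elements of certain quadratic forms}, Math. USSR Sbornik 16 (1972), 17--35.

\end{thebibliography}

\end{document}
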